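\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ol}{\overline}
\newcommand{\ms}{\mathscr}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\lras}{\,\longrightarrow\,}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}
\title[Anti-self-dual metrics on homotopy K3 surfaces]
{Anti-self-dual metrics on homotopy K3 surfaces and other simply connected four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed simply connected smooth four-manifold with
$2\chi+3\tau\le 0$ is homeomorphic to one carrying an anti-self-dual metric,
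provided that in the spin case it satisfies the $11/8$-inequality.
We also obtain such metrics on infinitely many exotic copies of the K3 surface
and of $\CP^2\#9\ol{\CP}{}^2$.
\end{abstract}
\maketitle

\section{Introduction}
In 1992 C.\,Taubes \cite{T92} proved that every closed oriented four-manifold
acquires an anti-self-dual (ASD) metric after connected sum with sufficiently
many copies of $\ol{\CP}{}^2$. It is a basic problem to decide which manifolds
carry such a metric without this stabilization. In the simply connected case
ASD metrics exist on all $k\ol{\CP}{}^2$ \cite{DF89,Fl91,LB91}, and the classical
indefinite example is the K3 surface. Donaldson and Friedman \cite{DF89} treated
connected sums of K3 surfaces with enough copies of $\ol{\CP}{}^2$.
LeBrun and Singer \cite{LS93} found ASD metrics on $\CP^2\#k\ol{\CP}{}^2$ for
$k\ge14$, and Rollin and Singer \cite{RS05} lowered this bound to $k\ge 10$.

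Apart from K3 itself, these indefinite examples are non-spin and satisfy
$2\chi+3\tau<0$. The metrics of \cite{LS93,RS05} are scalar-flat, and for
scalar-flat metrics this restriction cannot be removed, because an ASD metric
satisfies
\begin{align}\label{GB}
2\chi+3\tau=\frac1{4\pi^2}\int\Big(\frac{s^2}{24}-\frac{|{\rm Ric}_0|^2}2\Big).
\end{align}
As far as we know, the following questions have remained open.
Can the value $k=10$ be lowered, at least up to homeomorphism?
Does a homotopy K3 surface carry an ASD metric that is not conformally
hyper-K\"ahler? Is there a simply connected spin ASD manifold other than $S^4$
and K3? In this article we answer all three affirmatively.

Honda \cite{Hon13} studied the
compactified LeBrun spaces $\widehat{\ms O(-n)}$ by computing the deformation
cohomology of their twistor spaces as a module over the symmetry group, and then
passing to invariant parts. We make a similar computation for $N\times S^1$, where $N$ is a
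hyperbolic three-manifold. Here the obstruction space need not vanish. However,
only the summand generated by the circle action contributes to it, and a suitable
involution acts on it by $-1$. The quotient orbifold is therefore unobstructed,
and it can be desingularized with copies of $\widehat{\ms O(-2)}$.
In Section \ref{s:Kura} we carry this out for surgeries on symmetric links,
and prove the following.

\begin{theorem}\label{thm:odd}
Let $V$ be a simply connected non-spin four-manifold with $2\chi+3\tau\le0$,
or equivalently $b_-\ge 5b_++4$. Then $V$ is homeomorphic to a smooth manifold
which admits an ASD metric.
\end{theorem}

In Section \ref{s:symp} we take $N$ to be fibred over a circle. The resulting
four-manifolds are symplectic, which allows us to obtain spin examples and to
distinguish smooth structures.

\begin{theorem}\label{thm:symp}
\begin{enumerate}
\item[\em (i)] For every $n\ge1$ there are infinitely many mutually
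non-diffeomorphic symplectic four-manifolds which are homeomorphic to the elliptic
surface $E(n)$ and admit ASD metrics of negative scalar curvature.
In particular this holds for $E(1)=\CP^2\#9\ol{\CP}{}^2$ and for the K3 surface $E(2)$.
\item[\em (ii)] Let $V$ be a simply connected spin four-manifold with
$2\chi+3\tau\le0$ and $b_2\ge\frac{11}8|\tau|$. Then $V$ is homeomorphic to a smooth
manifold which admits an ASD metric.
\end{enumerate}
\end{theorem}

The inequality $b_2\ge\frac{11}8|\tau|$ is the one that the $11/8$-conjecture
asserts for all smooth spin manifolds. Subject to it, the two theorems settle the
existence problem up to homeomorphism in the whole region $2\chi+3\tau\le0$.
They do not decide whether the standard smooth structure on
$\CP^2\#9\ol{\CP}{}^2$ admits an ASD metric, or whether the standard K3 surface
admits one of negative scalar curvature.

Several ingredients come from earlier work. The desingularization is the
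Kummer-type construction of LeBrun and Singer \cite{LS94}, which LeBrun and Maskit
\cite{LM08} also used for conformally flat orbifolds. Panov and Petrunin
\cite{PP12} used the orbifolds $(N\times S^1)/\ZZ_2$ and their twistor spaces to
construct complex threefolds with prescribed fundamental group.
The model in Section \ref{ss:model} is suggested by the description of knot surgery
as a twisted fibre sum, due to Fintushel and Stern \cite{FS04}.

\vspace{3mm}\noindent{\bf Notation.}
The three- and four-manifolds in our statements are smooth, closed, connected and
oriented. We write $\chi$ and $\tau$ for the Euler characteristic and the signature.
The surface $E(n)$ is simply connected, has $b_+=2n-1$ and $b_-=10n-1$, and is spin
exactly when $n$ is even. By Freedman's theorem \cite{Fr82}, simply connected smooth
four-manifolds with indefinite intersection forms are homeomorphic if the forms have
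the same rank, signature and parity.

\section{The Kuranishi family of the orbifold}\label{s:Kura}
\subsection{The orbifold and its resolution}
Let $N$ be a three-manifold, and $\iota$ an orientation-reversing involution of $N$
with exactly $2m$ fixed points, $m\ge1$. Put $S^1=\RR/\ell\ZZ$, and extend $\iota$
to $N\times S^1$ by $(x,\theta)\mapsto(\iota x,-\theta)$. The extension preserves
orientation and has $4m$ fixed points. So
$$
X:=(N\times S^1)/\iota
$$
is an oriented orbifold with $4m$ singular points of type $\CC^2/\pm1$.
Let $M=M(N,\iota)$ be the manifold obtained by replacing a neighborhood of each
singular point with the disc bundle of degree $-2$ over $S^2$.
Equivalently, we blow up the fixed points and then divide by $\iota$.

\begin{lemma}\label{lemma:top}
If the space $N/\iota$ is simply connected, then so is $M$, and
$$
b_+(M)=m-1,\qquad b_-(M)=5m-1.
$$
In particular $2\chi(M)+3\tau(M)=0$.
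\end{lemma}

\begin{proof}
The space $X$ is the double mapping cylinder of two copies of the projection
$N\to N/\iota$, so it is simply connected. The passage from $X$ to $M$ exchanges
simply connected pieces along copies of $\RP^3$, so $M$ is simply connected too.
From $0=\chi(N\times S^1)=2\chi(X)-4m$ we get $\chi(M)=\chi(X)+4m=6m$.
The map $(x,\theta)\mapsto(x,-\theta)$ descends to $X$ and reverses its orientation.
Hence $\tau(X)=0$ and $\tau(M)=-4m$. This gives the Betti numbers.
\end{proof}

\subsection{The action of the involution on the obstruction space}
On an ASD orbifold let $D_+$ be the linearization of the self-dual Weyl curvature.
It maps trace-free symmetric two-tensors to sections of
$\ms W^+=S^2_0\Lambda^+$. The \emph{obstruction space} is $\ker D_+^*$.
For a manifold with twistor space $Z$, its complexification is $H^2(Z,\Theta_Z)$
\cite{DF89}. We say that the metric is \emph{unobstructed} if this space is zero.

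On a conformally flat four-manifold, the conformal Killing fields form a local
system $\mathfrak g$ with fibre $\so(5,1)$. It has a natural fine resolution
\cite{GG84,CD01}
\begin{align}\label{BGG}
0\lras\mathfrak g\lras T\lras S^2_0\stackrel{D}\lras
\ms W^+\oplus\ms W^-\stackrel{D'}\lras S^2_0\lras T\lras0.
\end{align}
Here $D=(D_+,D_-)$ is the linearized Weyl curvature, and
$D'(\psi_+,\psi_-)=D_+^*\psi_+-D_-^*\psi_-$.

\begin{proposition}\label{prop:unobs}
Suppose that $N$ is hyperbolic, that $\iota$ is an isometry, and that
$\ell\notin2\pi\ZZ$. Give $N\times S^1$ the product metric, which is conformally flat.
Then there are $\iota$-equivariant isomorphisms
\begin{align}\label{isom}
H^i(N\times S^1,\mathfrak g)\simeq H^i(N\times S^1,\RR)\otimes\epsilon,
\end{align}
where $\epsilon$ is the sign representation.
If moreover $b_1(N/\iota)=0$, the orbifold $X$ is unobstructed.
\end{proposition}

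\begin{proof}
In the upper half space model, the map
$(x_1,x_2,h,\theta)\mapsto(x_1,x_2,he^{i\theta})$ is a conformal covering
$H^3\times\RR\to S^4\backslash S^2$. So the holonomy preserves the splitting
$\RR^{5,1}=\RR^{3,1}\oplus\RR^2$. The group $\pi_1(N)$ acts on the first summand,
and the generator of $\pi_1(S^1)$ rotates the second through the angle $\ell$.
Thus we have an $\iota$-invariant decomposition
$$
\mathfrak g=\so(3,1)\,\oplus\,(\RR^{3,1}\otimes\RR^2)\,\oplus\,\so(2).
$$
We apply the K\"unneth formula to each summand.

For the first, $H^0(N,\so(3,1))=0$ because a lattice has trivial centralizer, and
$H^1(N,\so(3,1))=0$ by the Calabi--Weil rigidity theorem \cite{W62}.
The remaining groups vanish by Poincar\'e duality.
For the second, $H^*(S^1,\RR^2)=0$ because the rotation has no fixed vector.
The third summand is the trivial local system spanned by $\partial/\partial\theta$,
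and $\iota$ changes the sign of this vector field. This proves \eqref{isom}.

Suppose $b_1(N/\iota)=0$. Then $\iota$ acts as $-1$ on $H^1(N,\RR)$.
As it reverses the orientation of $N$, it acts as $+1$ on $H^2(N,\RR)$.
Hence it acts trivially on
$$
H^2(N\times S^1,\RR)=H^2(N,\RR)\oplus\big(H^1(N,\RR)\wedge d\theta\big).
$$
By \eqref{isom}, it acts as $-1$ on $H^2(N\times S^1,\mathfrak g)$.

An element of the obstruction space of $X$ is an $\iota$-invariant section $\psi$ of
$\ms W^+$ on $N\times S^1$ with $D_+^*\psi=0$. Then $(\psi,0)$ is a cocycle in
\eqref{BGG}. Its class in $H^2(N\times S^1,\mathfrak g)$ is invariant, hence zero.
So $\psi=D_+u$ for some $u$, and
$\|\psi\|^2=\langle D_+^*\psi,u\rangle=0$.
\end{proof}

We use the following form of the gluing theorem. It is due to Donaldson and Friedman
\cite{DF89} at smooth points and to LeBrun and Singer \cite{LS94} at
$\ZZ_2$-singularities. See also \cite{KS01} and \cite[Section 5]{LV16}.

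\begin{theorem}\label{thm:glue}
Let $X_1$ and $X_2$ be compact unobstructed ASD orbifolds with isolated singularities.
Let $x_1\in X_1$ and $x_2\in X_2$ be two smooth points, or two points of type
$\CC^2/\pm1$. Then the connected sum at $x_1$ and $x_2$ admits unobstructed ASD metrics.
\end{theorem}

The Fubini--Study metric on $\ol{\CP}{}^2$ is unobstructed, and so is the
compactified Eguchi--Hanson metric on $\widehat{\ms O(-2)}$ \cite{DF89,LS94}.

\begin{proposition}\label{prop:asd}
Suppose that $N$ admits a hyperbolic metric and that $N/\iota$ is simply connected.
Then $M(N,\iota)$ admits an unobstructed ASD metric.
If $m\ge2$, its conformal class contains a metric of negative scalar curvature.
\end{proposition}

\begin{proof}
By Dinkelbach and Leeb \cite{DL09}, a smooth action of a finite group on a closed
hyperbolic three-manifold is smoothly conjugate to an isometric action.
So Proposition \ref{prop:unobs} applies with $\ell=1$.
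Attaching $4m$ copies of $\widehat{\ms O(-2)}$ by Theorem \ref{thm:glue} gives the
metric on $M$.

The conformal class contains a metric whose scalar curvature $s$ is positive, zero or
negative everywhere. Suppose $s\ge0$. Since $b_+>0$, there is a non-zero harmonic
self-dual form $\alpha$, and it satisfies $\nabla^*\nabla\alpha+\frac s3\alpha=0$.
This forces $s=0$. Then the metric is Ricci-flat by \eqref{GB} and
Lemma \ref{lemma:top}, so the bundle $\Lambda^+$ is flat.
As $M$ is simply connected, $\ms W^+$ has non-zero parallel sections.
On a Ricci-flat manifold these lie in $\ker D_+^*$, which is a contradiction.
\end{proof}

\begin{remark}{\em
The dimensions agree with the index theorem. The Lefschetz formula gives
$b_1(N)=m-1$, so by \eqref{isom} the orbifold $X$ has $m$ conformally flat moduli.
Each Eguchi--Hanson space adds three parameters. The total is
$13m=-\frac12(15\chi+29\tau)(M)$.}
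\end{remark}

\subsection{Surgery on symmetric links}
Consider the involution $x\mapsto-x$ of $S^3=\RR^3\cup\{\infty\}$.
The complement of its two fixed points is $S^2\times\RR$, on which it acts by the
antipodal map of $S^2$. So a link diagram $\ms D$ in $\RP^2$ lifts to a diagram in
$S^2$ of an invariant link $L$.

Suppose that $\ms D$ has $m-1$ components, none of them contractible in $\RP^2$.
Then $L$ also has $m-1$ components, and each is invariant.
Each has a neighborhood $S^1\times D^2$ on which the involution is
\begin{align}\label{inv}
(w,z)\longmapsto(-w,\ol z).
\end{align}
The curve $z=1$ has linking number zero with the core, because the involution
preserves both oriented curves and reverses the orientation of $S^3$.
Therefore $0$-surgery replaces $S^1\times D^2$ by $D^2\times S^1$, and the involution
extends by the same formula \eqref{inv}, with two fixed points $(0,\pm1)$.
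Performing $0$-surgery on all components, we obtain a manifold $N_{\ms D}$ with an
involution $\iota$ having $2+2(m-1)=2m$ fixed points.

\begin{lemma}\label{lemma:pi1}
The space $N_{\ms D}/\iota$ is simply connected.
\end{lemma}

\begin{proof}
By \cite{A68}, its fundamental group is the quotient of the orbifold fundamental group
$\pi_1(N_{\ms D})\rtimes\ZZ_2$ by the subgroup generated by elements with fixed points.
The core of each new solid torus is a product of two such elements, and it is
homotopic to a meridian of $L$. The meridians normally generate $\pi_1(N_{\ms D})$,
and an element with a fixed point maps to the generator of $\ZZ_2$.
So the quotient is trivial.
\end{proof}

To achieve hyperbolicity we use a theorem of Futer and Purcell \cite{FP07}, combined
with geometrization. It says the following. Suppose that a link in $S^3$ has a prime,
twist-reduced diagram in which every twist region has at least $6$ crossings, and every
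component passes through at least $7$ twist regions, counted with multiplicity.
Then every non-trivial Dehn filling of all the components is hyperbolic.

A connected diagram is prime if no two regions share two edges. It is twist-reduced if
any two crossings at which the same pair of regions are diagonally opposite belong to
the same twist region.

\begin{proposition}\label{prop:link}
For every $m\ge2$ there is a diagram $\ms D$ as above such that $N_{\ms D}$ is
hyperbolic and $M(N_{\ms D},\iota)$ is not spin.
\end{proposition}

\begin{proof}
Put $r=m+3$, and take lines $l_1,\dots,l_r$ in general position in $\RP^2$.
Smooth the four vertices $l_1\cap l_j$ with $2\le j\le5$.
At each other vertex $l_i\cap l_j$ with $i<j$, let $l_j$ pass over $l_i$.
The smoothings join $l_1,\dots,l_5$ into one component, which is non-contractible since
$5$ is odd. So we obtain a diagram $\ms D_0$ with $m-1$ non-contractible components.
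Now insert four full twists at every vertex, so that each smoothed vertex becomes a
twist region with $8$ crossings, and each other vertex one with $9$ crossings.
Call the result $\ms D$. Its components are homotopic to those of $\ms D_0$.

We check the hypotheses of \cite{FP07} for the lift of $\ms D$ to $S^2$.
The lines lift to great circles. These cut $S^2$ into convex polygons, any two of which
meet in the empty set, a vertex or an edge. The regions of the lifted diagram are these
polygons and the bigons inside the twist regions. Two polygons share at most one edge,
and the two edges of a bigon lie on different polygons. So the diagram is prime.
Next suppose that a pair of regions is diagonally opposite at two crossings.
If one of the regions is a bigon, both crossings lie in its twist region.
Otherwise the regions are two polygons, and both crossings lie in the twist region at
their unique common vertex. So the diagram is twist-reduced.
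Finally each component passes through at least $2(r-1)\ge8$ twist regions.
Thus $N_{\ms D}$ is hyperbolic.

Write $M$ and $M_0$ for the four-manifolds associated with $\ms D$ and $\ms D_0$.
If $m=2$ then $\tau(M)=-8$, and $M$ is not spin by Rokhlin's theorem.
Suppose $m\ge3$. Then $l_r$ is a component of $\ms D_0$ lying above all the others.
The cone from its lift to the fixed point $\infty\in S^3$ is an invariant disc which
misses the other components. Capping it off in the surgery solid torus, we get an
invariant sphere $S\subset N_{\ms D_0}$ through exactly two fixed points.
The sphere $S\times\{0\}$ has trivial normal bundle in $N_{\ms D_0}\times S^1$.
Blow up the fixed points, using local complex structures for which this sphere is
a complex curve. Its proper transform has square $-2$, and doubly covers a sphere of
square $-1$ in $M_0$. Hence $M_0$ is not spin.

The insertion of twists at a vertex amounts to surgeries with coefficients $\pm1/4$ and
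$\mp1/4$ on a small circle $c$ around the two strands and on its image $\iota(c)$.
The two resulting changes in the framing of each component of the link cancel.
So $M$ is obtained from $M_0$ by removing neighborhoods $T^2\times D^2$ of the tori
$c\times S^1$ and regluing them by linear maps of $T^3$ which are congruent to the
identity modulo $2$. Such a map fixes every spin structure on $T^3$.
Therefore a spin structure on $M$ would give one on $M_0$, and $M$ is not spin.
\end{proof}

\noindent{\em Proof of Theorem \ref{thm:odd}.}
If $b_+(V)=0$, then $V$ is homeomorphic to some $k\ol{\CP}{}^2$ by the theorems of
Donaldson \cite{D83} and Freedman, and this manifold has ASD metrics.
Otherwise put $m=b_+(V)+1\ge2$ and $k=b_-(V)-(5m-1)\ge0$.
By Lemmas \ref{lemma:top} and \ref{lemma:pi1} and Propositions \ref{prop:asd} and
\ref{prop:link}, there is a simply connected non-spin manifold $M$ with $b_+=m-1$ and
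$b_-=5m-1$ which has an unobstructed ASD metric.
Then $M\#k\ol{\CP}{}^2$ is homeomorphic to $V$, and it admits an ASD metric by
Theorem \ref{thm:glue}.
\hfill$\square$

\section{Anti-self-dual metrics on symplectic manifolds}\label{s:symp}
Let $\Sigma$ be a closed oriented surface of genus $g$. Let $j_1$ and $j_2$ be
orientation-preserving involutions of $\Sigma$, each with $2n$ fixed points, $n\ge1$.
The maps
$$
(x,t)\longmapsto(j_1x,-t),\qquad(x,t)\longmapsto(j_2x,1-t)
$$
generate an infinite dihedral group acting on $\Sigma\times\RR$.
We write $N(j_1,j_2)$ for the quotient by its cyclic subgroup of index two.
This is the mapping torus of $j_1j_2$. It inherits an orientation-reversing involution
$\iota$ with $4n$ fixed points, so that $m=2n$ in the notation of Section \ref{s:Kura}.

The map $\pi_1(\Sigma)\to\pi_1(\Sigma/j_i)$ is onto, since $j_i$ has a fixed point.
Let $R_i$ be its kernel. The space $N(j_1,j_2)/\iota$ is the double mapping cylinder of
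the two projections $\Sigma\to\Sigma/j_i$, so its fundamental group is
$\pi_1(\Sigma)/R_1R_2$. Let $e\in H^2(N(j_1,j_2),\ZZ)$ be the Euler class of the tangent
bundle along the fibres. We look for involutions with the following properties:
\begin{enumerate}
\item[(a)] $R_1R_2=\pi_1(\Sigma)$,
\item[(b)] $e$ is divisible by $2g-2$,
\item[(c)] the mapping class of $j_1j_2$ is pseudo-Anosov.
\end{enumerate}

\subsection{A reducible model}\label{ss:model}
Fix $n\ge1$ and $h\ge2$. Take a surface of genus $n-1$ with its hyperelliptic
involution, which for $n=1$ is a rotation of the sphere. Remove two discs exchanged by
the involution, and call the result $\Sigma'$. Attach two copies $A$ and $A'$ of a
surface of genus $h$ with one boundary circle. We obtain a surface $\Sigma$ of genus
$$
g=2h+n-1,
$$
with an involution $j$ which exchanges $A$ and $A'$ and has $2n$ fixed points.

Let $\Phi:A\to A$ be the monodromy of a fibred knot of genus $h$ in $S^3$, for instance
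a connected sum of trefoils. Extend it by the identity to $\Sigma$, and put
$$
j_1=j,\qquad j_2=\Phi j\Phi^{-1}.
$$
Then $j_1j_2$ equals $\Phi^{-1}$ on $A$, $j\Phi j$ on $A'$, and the identity on $\Sigma'$.

\begin{lemma}\label{lemma:model}
The pair $(j_1,j_2)$ satisfies {\em (a)} and {\em (b)}.
\end{lemma}

\begin{proof}
Take a fixed point of $j$ as base point, and join it to $A$ by an arc in $\Sigma'$.
The group $Q=\pi_1(\Sigma)/R_1R_2$ is generated by $\pi_1(A)$, because $\Sigma'/j$ is
a disc. For any loop $x$ we have $j_i(x)x^{-1}\in R_i$, so $x$ and $j_1j_2(x)$ agree
in $Q$. Thus $Q$ is a quotient of the group obtained from $\pi_1(A)$ by imposing
$\Phi(x)=x$ for all $x$. The latter is the fundamental group of the open book
$(A,\Phi)$, which is $S^3$. This proves (a).

For the same reason $\Phi-1$ is invertible on $H_1(A,\ZZ)$. By the Wang sequence,
$H_1(N(j_1,j_2),\ZZ)$ is torsion free, and $H_2(N(j_1,j_2),\ZZ)$ is generated by the
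fibre and by tori $\gamma\times S^1$ with $\gamma\subset\Sigma'$.
The class $e$ takes the value $2-2g$ on the fibre and vanishes on these tori.
This proves (b).
\end{proof}

\subsection{Making the monodromy pseudo-Anosov}
Let $\ms C$ be the set of essential separating simple closed curves in $\Sigma$ whose
conjugacy classes lie in $R_2$. Let $G$ be the subgroup of the mapping class group
generated by the Dehn twists $T_c$ with $c\in\ms C$.

\begin{lemma}\label{lemma:twist}
If a diffeomorphism $\psi$ represents an element of $G$, then the pair
$(j_1,\psi j_2\psi^{-1})$ satisfies {\em (a)} and {\em (b)}.
\end{lemma}

\begin{proof}
The twist $T_c$ changes a loop by inserting conjugates of $c^{\pm1}$, so it preserves
$R_2$. The kernel associated with $\psi j_2\psi^{-1}$ is $\psi(R_2)=R_2$.
Hence (a) persists.

Let $U\Sigma$ be the circle bundle of tangent directions, and put $d=2g-2$.
By the Gysin and Wang sequences, (b) holds if and only if the monodromy fixes a class in
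$H^1(U\Sigma,\ZZ/d)$ which takes the value $1$ on the circle fibre.
A twist along a separating curve acts trivially on $H_1(U\Sigma,\ZZ)$, since its lift
is a twist along a separating torus. The new monodromy is
$j_1j_2\cdot(j_2\psi j_2)\psi^{-1}$, which differs from $j_1j_2$ by a product of such
twists. Hence (b) persists.
\end{proof}

\begin{lemma}\label{lemma:curve}
For $i=1,2$, some curve in $\ms C$ is not preserved by $j_i$ up to isotopy.
\end{lemma}

\begin{proof}
In $\Sigma/j_2$ take an embedded arc which joins two branch points and runs once over
a handle. Its preimage is a non-separating simple closed curve $a$ lying in $R_2$.
Every homology class having intersection number $1$ with $a$ is represented by a simple
closed curve $b$ meeting $a$ once. The boundary of a neighborhood of $a\cup b$
represents the commutator of $a$ and $b$, so it belongs to $\ms C$.

Suppose that $j_i$ preserves all these boundaries. As $g>2$, it preserves the side of
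genus one of each of them. So it preserves all the planes
$\langle a,b\rangle\subset H_1(\Sigma,\RR)$. It then preserves $\langle a\rangle$, and
acts as a scalar on $H_1(\Sigma,\RR)/\langle a\rangle$. This is impossible, since the
two eigenspaces of $j_i$ have dimensions $2h$ and $2h+2n-2$, both greater than one.
\end{proof}

We recall some facts about the curve graph of $\Sigma$. It is Gromov hyperbolic, and a
mapping class acts on it loxodromically if and only if it is pseudo-Anosov \cite{MM99}.
A pseudo-Anosov class $\alpha$ has attracting and repelling points $\alpha^+$ and
$\alpha^-$ in the boundary. The stabilizer of $\alpha^+$ also fixes $\alpha^-$, and is
an extension of $\ZZ$ by a finite group \cite{BF02}. In particular this stabilizer
contains only finitely many elements of finite order, and no Dehn twist.

\begin{proposition}\label{prop:pA}
There exists $\psi\in G$ such that $j_1\psi j_2\psi^{-1}$ is pseudo-Anosov.
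\end{proposition}

\begin{proof}
First we show that $G$ contains a pseudo-Anosov element. Take a pseudo-Anosov map of
$\Sigma/j_2$ with the branch points marked. A power of it lifts to a pseudo-Anosov map
$\zeta$ of $\Sigma$ commuting with $j_2$. Then $\zeta$ preserves $R_2$, and hence $\ms C$.
For $c\in\ms C$ and large $k$, the curves $c$ and $c'=\zeta^k(c)$ fill $\Sigma$.
So $T_cT_{c'}^{-1}\in G$ is pseudo-Anosov by Thurston's construction
\cite[Chapter 14]{FM12}.

Next suppose that $j_i$ fixes the attracting point of every pseudo-Anosov element of $G$.
Choose one such element $\alpha$. Then all the involutions $\gamma^{-1}j_i\gamma$ with
$\gamma\in G$ fix $\alpha^+$, so there are only finitely many of them.
Hence for every $c\in\ms C$ some power of $T_c$ commutes with $j_i$, which means that
$j_i$ preserves $c$. This contradicts Lemma \ref{lemma:curve}.
Therefore there are pseudo-Anosov elements $\alpha,\beta\in G$ with
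\begin{align}\label{move}
j_1\alpha^+\neq\alpha^+,\qquad j_2\beta^-\neq\beta^-.
\end{align}

Choose $\gamma\in\{1,T_c\}$ with $\gamma\beta^+\ne\alpha^-$, and put
$\psi_k=\alpha^k\gamma\beta^k$. Fix a vertex $o$ of the curve graph.
As $k\to\infty$, we have $\psi_ko\to\alpha^+$ and $\psi_k^{-1}o\to\beta^-$.
Write $y=\psi_ko$ and $j'=\psi_kj_2\psi_k^{-1}$.
The distances $d(o,j_1o)$ and $d(y,j'y)$ are independent of $k$, while $d(o,y)\to\infty$.
By \eqref{move}, the Gromov products
$$
(y\,|\,j_1y)_o\quad\text{and}\quad
(o\,|\,j'o)_y=(\psi_k^{-1}o\,|\,j_2\psi_k^{-1}o)_o
$$
stay bounded. Consider the translates of a geodesic $[o,y]$ under the dihedral group
generated by $j_1$ and $j'$, joined consecutively by segments of bounded length.
This path consists of long geodesics with bounded overlap at the junctions, so it is a
quasi-geodesic when $k$ is large. The element $j_1j'$ translates along it, and is
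therefore pseudo-Anosov.
\end{proof}

From now on we replace $j_2$ by $\psi j_2\psi^{-1}$, so that (a), (b) and (c) all hold.
We write $N=N(j_1,j_2)$ and $M_{n,h}=M(N,\iota)$.

\subsection{The canonical class}
\begin{proposition}\label{prop:K}
The manifold $M_{n,h}$ has a symplectic form $\omega$ whose canonical class $K$ is
divisible by $g-1$ and satisfies $K\cdot[\omega]>0$.
\end{proposition}

\begin{proof}
Take a closed two-form $\omega_N$ on $N$ which is positive on the fibres.
Since $\iota$ preserves the fibration and the orientation of the fibres, we may average
and suppose that $\omega_N$ is invariant. Then
$\omega_0=\omega_N+dt\wedge d\theta$ is an invariant symplectic form on $N\times S^1$.
Its canonical class $K_0$ is the pull-back of $-e$. Since $e$ and $\omega_N$ both come
from $N$, we have $K_0\cdot[\omega_0]=(2g-2)\ell>0$.

By the equivariant Darboux theorem, each singular point of $X$ is symplectically
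modelled on $\CC^2/\pm1$. Replacing it by the minimal resolution, with a small
exceptional curve, we get a symplectic form $\omega$ on $M_{n,h}$.
Let $p:\tilde M\to N\times S^1$ be the blow-up of the fixed points, and
$q:\tilde M\to M_{n,h}$ the branched double covering.
The resolution is crepant, so $q^*K=p^*K_0$. For $x\in H^2(M_{n,h},\ZZ)$, property (b) gives
$$
2K\cdot x=p^*K_0\cdot q^*x\in(2g-2)\ZZ.
$$
The manifold $M_{n,h}$ is simply connected by (a), so unimodularity shows that $K$ is
divisible by $g-1$. Finally $q^*[\omega]-p^*[\omega_0]$ is a combination of exceptional
classes, and hence $2K\cdot[\omega]=K_0\cdot[\omega_0]>0$.
\end{proof}

\noindent{\em Proof of Theorem \ref{thm:symp}.}
(i) By (c) and Thurston's hyperbolization theorem for mapping tori \cite{O96}, the
manifold $N$ is hyperbolic. By (a) and Proposition \ref{prop:asd}, $M_{n,h}$ has an
unobstructed ASD metric of negative scalar curvature.
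By Lemma \ref{lemma:top} it is simply connected, with $b_+=2n-1$ and $b_-=10n-1$.
If $n$ is odd, the signature $-8n$ is not divisible by $16$, so $M_{n,h}$ is not spin.
If $n$ is even, then $g-1=2h+n-2$ is even, so $M_{n,h}$ is spin by
Proposition \ref{prop:K}. In both cases it is homeomorphic to $E(n)$.

For $n\ge2$ we have $b_+>1$. Such a manifold has only finitely many Seiberg--Witten
basic classes, and by Taubes \cite{T94} the canonical class of any symplectic form is one
of them. For $n=1$ we have $b_+=1$ and $b_-=9$. In this case the invariant defined by
small perturbations is independent of the metric, and again there are finitely many
basic classes \cite{Sz96}. The class $K$ is basic for this invariant, because
$K\cdot[\omega]>0$ means that no wall separates the small perturbations from those used
by Taubes \cite{LL95}.
Thus for every $n$, the manifold $M_{n,h}$ has a non-zero basic class divisible by
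$2h+n-2$. A given smooth manifold has this property for only finitely many $h$.
Letting $h\to\infty$, we obtain infinitely many diffeomorphism types.

(ii) By Rokhlin's theorem $\tau(V)=-16s$ for an integer $s$, and the two hypotheses
read $3s\le b_+(V)\le4s-1$. Put $k=4s-b_+(V)$, so that $1\le k\le s$.
Form the connected sum of $M_{2(s-k+1),2}$ and $k-1$ copies of $M_{2,2}$.
It is spin, its signature is $-16s$, and
$$
b_+=4(s-k+1)-1+3(k-1)=4s-k.
$$
So it is homeomorphic to $V$. It admits an ASD metric by Theorem \ref{thm:glue}.
\hfill$\square$

\vspace{3mm}
All the manifolds $M(N,\iota)$ satisfy $2\chi+3\tau=0$, and connected sums with one
another or with $\ol{\CP}{}^2$ decrease this number. So the construction does not reach
$\CP^2\#k\ol{\CP}{}^2$ for $k\le8$. We do not know the diffeomorphism types of the
manifolds in Proposition \ref{prop:link}. By Proposition \ref{prop:asd}, it would be
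enough to find one hyperbolic $N$ with $M(N,\iota)$ diffeomorphic to $E(1)$, or to $E(2)$,
in order to answer the corresponding question for the standard smooth structure.

\begin{thebibliography}{Hon13}
\bibitem[A68]{A68} M.\,A.\,Armstrong, \emph{The fundamental group of the orbit space of a discontinuous group}, Proc. Cambridge Philos. Soc. 64 (1968).
\bibitem[BF02]{BF02} M.\,Bestvina, K.\,Fujiwara, \emph{Bounded cohomology of subgroups of mapping class groups}, Geom. Topol. 6 (2002).
\bibitem[CD01]{CD01} D.\,Calderbank, T.\,Diemer, \emph{Differential invariants and curved Bernstein--Gelfand--Gelfand sequences}, J. Reine Angew. Math. 537 (2001).
\bibitem[DL09]{DL09} J.\,Dinkelbach, B.\,Leeb, \emph{Equivariant Ricci flow with surgery and applications to finite group actions on geometric 3-manifolds}, Geom. Topol. 13 (2009).
\bibitem[D83]{D83} S.\,Donaldson, \emph{An application of gauge theory to four-dimensional topology}, J. Differential Geom. 18 (1983).
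\bibitem[DF89]{DF89} S.\,Donaldson, R.\,Friedman, \emph{Connected sums of self-dual manifolds and deformations of singular spaces}, Nonlinearity 2 (1989).
\bibitem[FM12]{FM12} B.\,Farb, D.\,Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.
\bibitem[FS04]{FS04} R.\,Fintushel, R.\,Stern, \emph{Families of simply connected 4-manifolds with the same Seiberg--Witten invariants}, Topology 43 (2004).
\bibitem[Fl91]{Fl91} A.\,Floer, \emph{Self-dual conformal structures on $l\CP^2$}, J. Differential Geom. 33 (1991).
\bibitem[Fr82]{Fr82} M.\,Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982).
\bibitem[FP07]{FP07} D.\,Futer, J.\,Purcell, \emph{Links with no exceptional surgeries}, Comment. Math. Helv. 82 (2007).
\bibitem[GG84]{GG84} J.\,Gasqui, H.\,Goldschmidt, \emph{D\'eformations infinit\'esimales des structures conformes plates}, Progr. Math. 52, Birkh\"auser, 1984.
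\bibitem[Hon13]{Hon13} N.\,Honda, \emph{Deformation of LeBrun's ALE metrics with negative mass}, Comm. Math. Phys. 322 (2013); arXiv:1204.4857.
\bibitem[KS01]{KS01} A.\,Kovalev, M.\,Singer, \emph{Gluing theorems for complete anti-self-dual spaces}, Geom. Funct. Anal. 11 (2001). See also \emph{Gluing theorems for anti-self-dual metrics}, arXiv:math/9802055.
\bibitem[LB91]{LB91} C.\,LeBrun, \emph{Explicit self-dual metrics on $\CP^2\#\cdots\#\CP^2$}, J. Differential Geom. 34 (1991).
\bibitem[LM08]{LM08} C.\,LeBrun, B.\,Maskit, \emph{On optimal 4-dimensional metrics}, J. Geom. Anal. 18 (2008).
\bibitem[LS93]{LS93} C.\,LeBrun, M.\,Singer, \emph{Existence and deformation theory for scalar-flat K\"ahler metrics on compact complex surfaces}, Invent. Math. 112 (1993).
\bibitem[LS94]{LS94} C.\,LeBrun, M.\,Singer, \emph{A Kummer-type construction of self-dual 4-manifolds}, Math. Ann. 300 (1994).
\bibitem[LL95]{LL95} T.-J.\,Li, A.\,Liu, \emph{General wall crossing formula}, Math. Res. Lett. 2 (1995).
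\bibitem[LV16]{LV16} M.\,Lock, J.\,Viaclovsky, \emph{Quotient singularities, eta invariants, and self-dual metrics}, Geom. Topol. 20 (2016).
\bibitem[MM99]{MM99} H.\,Masur, Y.\,Minsky, \emph{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. 138 (1999).
\bibitem[O96]{O96} J.-P.\,Otal, \emph{Le th\'eor\`eme d'hyperbolisation pour les vari\'et\'es fibr\'ees de dimension 3}, Ast\'erisque 235 (1996).
\bibitem[PP12]{PP12} D.\,Panov, A.\,Petrunin, \emph{Telescopic actions}, Geom. Funct. Anal. 22 (2012).
\bibitem[RS05]{RS05} Y.\,Rollin, M.\,Singer, \emph{Non-minimal scalar-flat K\"ahler surfaces and parabolic stability}, Invent. Math. 162 (2005).
\bibitem[Sz96]{Sz96} Z.\,Szab\'o, \emph{Exotic 4-manifolds with $b_2^+=1$}, Math. Res. Lett. 3 (1996).
\bibitem[T92]{T92} C.\,Taubes, \emph{The existence of anti-self-dual conformal structures}, J. Differential Geom. 36 (1992).
\bibitem[T94]{T94} C.\,Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994).
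\bibitem[W62]{W62} A.\,Weil, \emph{On discrete subgroups of Lie groups II}, Ann. of Math. 75 (1962).
\end{thebibliography}
\end{document}
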